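\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\MA}{\operatorname{MA}_{\R}}
\newcommand{\MV}{\operatorname{MV}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Linear systems in K\"ahler classes\\ and loss of mass without Lelong numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every K\"ahler class on a compact K\"ahler manifold of dimension $n$ contains an analogue of a base point free linear system, even if the manifold has no subvarieties of positive dimension other than itself. It consists of $n+1$ closed positive currents with zero Lelong numbers, supported on compact pluripolar sets with no common point. Their potentials define a proper pluriharmonic map to $\R^n$ which turns non-pluripolar products into real Monge-Amp\`ere measures. We deduce a Bernstein-Kushnirenko formula in every K\"ahler class, and we show that every log-concave pattern of loss of mass is realized by a current with zero Lelong numbers.
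\end{abstract}

\noindent\textbf{\textit{Keywords:}} non-pluripolar product, Lelong number, transcendental class, mixed volume.

\noindent\textbf{\textit{Mathematics Subject Classification 2010:}} 32U15, 32Q15, 32U40.

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n$. We write $\{S\}$ for the cohomology class of a closed current $S$. For two $(m,m)$-classes, $\gamma\le\gamma'$ means that $\gamma'-\gamma$ contains a closed positive current. The non-pluripolar product of \cite{BEGZ} is monotone: if $T_j,T'_j$ are cohomologous closed positive $(1,1)$-currents and $T_j$ is more singular than $T_j'$ for $1\le j\le m$, then
\begin{equation}\label{mono}
\{\langle T_1\wedge\cdots\wedge T_m\rangle\}\le\{\langle T'_1\wedge\cdots\wedge T'_m\rangle\},
\end{equation}
see \cite[Theorem 1.1]{Vu1} and also \cite{BEGZ,DDL1,WN2}.

Vu \cite{Vu2} proved that Lelong numbers force a loss of mass in (\ref{mono}). Suppose that the classes are big and that the $T_j'$ have minimal singularities. If every $T_j$ has a larger generic Lelong number than $T'_j$ along some subvariety of dimension at least $n-m$, then the inequality is strict. Mass can also be lost when all Lelong numbers vanish, see \cite{DoVu}, and \cite{LX} for the local problem. This leaves two questions. Which losses of mass actually occur in a given class? And how much of them is seen by Lelong numbers?

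For the class of an ample line bundle, singularities are produced from $n+1$ sections $s_0,\dots,s_n$ of some power of it having no common zero. Convex functions of the $\log|s_i|$ give currents whose masses are mixed volumes, by the Bernstein-Kushnirenko theorem or its pluripotential form \cite{DDL2}. A general K\"ahler class has no sections, and $X$ may contain no hypersurface. Our first main result provides a substitute for the functions $\log|s_i|$ in every K\"ahler class.

\begin{theorem}\label{th1}
Let $\omega_1,\dots,\omega_N$ be K\"ahler forms on $X$ and let $\eps>0$. There exist $\omega_i$-psh functions $\psi_i$, $1\le i\le N$, with the following properties.
\begin{itemize}
\item[(i)] The set $K_i:=\{\psi_i=-\infty\}$ is compact, and $\omega_i+\ddc\psi_i=0$ on $X\setminus K_i$.
\item[(ii)] The function $e^{-c\psi_i}$ is integrable for every $c>0$. In particular, all Lelong numbers of $\psi_i$ vanish.
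\item[(iii)] For every set $I$ of $n+1$ indices, $\max_{i\in I}\psi_i$ is continuous with values in $[-\eps,\eps]$. In particular, $\bigcap_{i\in I}K_i=\varnothing$.
\end{itemize}
\end{theorem}

By (i), $-\psi_i$ is a strictly psh exhaustion of $X\setminus K_i$. So $X$ is covered by $n+1$ Stein open sets with pluripolar complements, just as a projective manifold is covered by $n+1$ affine ones. The number $n+1$ is optimal, because a cover by $n$ Stein open sets would give $H^n(X,K_X)=0$.

A current as in (i) is called \emph{plurisupported}. The question of finding one in a transcendental class goes back to Witt Nystr\"om \cite{WN1} and McCleerey \cite{McC}. Tosatti \cite{Tos} left it open and constructed instead currents supported on a set of Lebesgue measure zero. A single plurisupported current, however, gives no control on higher products. The point of Theorem \ref{th1} is the general position property (iii), which lets us compute them.

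Fix a K\"ahler form $\omega$ and put $\alpha:=\{\omega\}$. Let $\psi_0,\dots,\psi_n$ be given by Theorem \ref{th1} for $n+1$ copies of $\omega$. Put
$$X^\circ:=X\setminus(K_0\cup\dots\cup K_n),\qquad L:=(\psi_1-\psi_0,\dots,\psi_n-\psi_0):X^\circ\to\R^n.$$
Let $\Sigma:=\operatorname{conv}(0,e_1,\dots,e_n)\subset\R^n$ be the standard simplex. Denote by $h_P$ the support function of a nonempty compact convex set $P$. We write $\MA$ for the mixed real Monge-Amp\`ere measure and $\MV$ for the mixed volume. They are normalized by $\MA(f,\dots,f)=\det(f'')\,dx$ and $\MV(P,\dots,P)=\vol(P)$.

\begin{theorem}\label{th2}
The map $L$ is pluriharmonic and proper. For every convex function $f$ on $\R^n$ with $f\le h_\Sigma+O(1)$, the function $u_f:=\psi_0+f\circ L$ extends to an $\omega$-psh function on $X$ with zero Lelong numbers. For any such $f_1,\dots,f_n$, we have
\begin{equation}\label{push}
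L_*\big\langle\wedge_{j=1}^n(\omega+\ddc u_{f_j})\big\rangle=n!\Big(\int_X\alpha^n\Big)\MA(f_1,\dots,f_n).
\end{equation}
In particular, the currents $T_P:=\omega+\ddc u_{h_P}$, for $P\subset\Sigma$ nonempty, compact and convex, satisfy
\begin{equation}\label{BK}
\int_X\langle T_{P_1}\wedge\dots\wedge T_{P_n}\rangle=n!\,\MV(P_1,\dots,P_n)\int_X\alpha^n.
\end{equation}
\end{theorem}

This has the following consequence for the two questions above.

\begin{corollary}\label{cor1}
Let $\alpha$ be a K\"ahler class on $X$. Let $1=v_0\ge v_1\ge\dots\ge v_n\ge0$ be real numbers with $v_k^2\ge v_{k-1}v_{k+1}$ for $0<k<n$. Then there is a closed positive current $T\in\alpha$ with zero Lelong numbers such that
$$\{\langle T^k\rangle\}=v_k\,\alpha^k\qquad\text{for }1\le k\le n.$$
\end{corollary}

For a current with analytic singularities, the normalized masses of its powers satisfy the hypotheses of Corollary \ref{cor1}, by the Khovanskii-Teissier inequalities. Hence every sequence of masses that analytic singularities can produce, on any manifold of dimension $n$, occurs in every K\"ahler class without any Lelong number. The corollary can be seen as a transcendental counterpart of the realization of log-concave sequences by Shephard \cite{She} and Huh \cite{Huh}.

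Theorem \ref{th2} also places the toric potentials of projective space isometrically inside every K\"ahler class. Let $d_1$ be Darvas' distance \cite{Dar}, not divided by the volume. For a continuous convex function $g$ on $\Sigma$, put $g^*(x):=\max_{a\in\Sigma}(a\cdot x-g(a))$.

\begin{corollary}\label{cor2}
For continuous convex functions $g_1,g_2$ on $\Sigma$, the $\omega$-psh functions $u_{g_1^*},u_{g_2^*}$ are bounded and
$$d_1(u_{g_1^*},u_{g_2^*})=n!\Big(\int_X\alpha^n\Big)\int_\Sigma|g_1-g_2|\,dx.$$
\end{corollary}

We now describe the method. We work with bounded potentials whose currents are supported where the potential touches a smooth strictly $\omega$-psh \emph{floor}. We lower the floor in one coordinate ball at a time. In that ball, the current is replaced by thin tubes around a local divisor with real multiplicities. A Cousin problem on a Stein open subset of $X$ then glues the result to the old current with no error. After running through a partition of unity, the floor has dropped by a constant and has recovered its original curvature. The process can therefore be repeated forever. Random choices of the local divisors give the general position.

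The local approximation of a current by divisors lying near its support is due to Duval-Sibony \cite{DS} and Guedj \cite{Gue}, following Demailly \cite{Dem82}. The nested tubes are reminiscent of Wermer's construction \cite{Wer}, and the ball-by-ball scheme of Donaldson's \cite{Don}. Strict positivity of the floor is essential, and we do not treat classes which are only big.

Section \ref{sec2} explains how to lower the floor. The results stated above are proved in Section \ref{sec3}.

\section{Lowering the floor}\label{sec2}

We use $\ddc=\frac i\pi\partial\db$. A pluriharmonic function $H$ is then of the form $\log|G|$, with $G$ holomorphic, if and only if $d^cH$ has integral periods. By a \emph{chart} we mean holomorphic coordinates defined near the closed ball $\overline B_6\subset\C^n$, where $B_r$ is the ball of radius $r$ centered at the origin. Volumes refer to a fixed volume form on $X$.

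Let $\omega$ be a K\"ahler form and let $F$ be a smooth function with $\omega+\ddc F>0$. A continuous $\omega$-psh function $u$ is said to be \emph{$\omega$-flat above $F$} if
$$u\ge F\ \text{ on }X,\qquad\omega+\ddc u=0\ \text{ on }\{u>F\}.$$
For example, $F$ is $\omega$-flat above itself. The goal of this section is the following.

\begin{proposition}\label{step}
Let $u_i$ be $\omega_i$-flat above the same function $F$, for $1\le i\le N$. Let $\rho\ge0$ be a smooth function with compact support in the ball $B_1$ of a chart, such that
\begin{equation}\label{room}
\omega_i+\ddc\big(F-(n+1)\rho\big)>0\quad\text{for every }i.
\end{equation}
Then for every $\eps>0$ there are functions $u_i'$, $\omega_i$-flat above $F-\rho$, and compact sets $E_i\subset\{u_i\le F+\eps\}$ such that:
\begin{itemize}
\item[(a)] $u_i'\le u_i+\eps$ on $X$, and $u_i'\ge u_i-\eps$ outside $E_i$;
\item[(b)] $\vol(E_i)\le\eps$, and any $n+1$ of the sets $E_i$ have empty intersection.
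\end{itemize}
\end{proposition}

In the next three lemmas, we fix $\eps>0$ and an index $i$, which we omit. Write $\omega=\ddc q$ near $\overline B_6$ and put
$$U:=u+q,\qquad\Phi:=F+q,\qquad\eta:=u-F.$$
On $\{\eta>0\}$, the function $\eta$ is smooth and $-\ddc\eta=\omega+\ddc F>0$, and $U$ is pluriharmonic there. Hence $\{\eta>s\}\cap B_r$ is Stein for $s>0$ and $r\le 6$. The letter $k$ denotes a large integer. Constants denoted by $C$, or implied in $O(\cdot)$, may depend on $\omega,u,F,\rho,\eps$, but not on $k$ nor on the parameters $c_j$ and $f$ introduced below.

\begin{lemma}\label{local}
Let $R\in\{4,5\}$ and $s,M>0$. The following holds for $k$ large. If $G$ is holomorphic on $\{\eta>s\}\cap B_R$ and $\big|\log|G|-kU\big|\le M$, then there is a holomorphic function $f$ on $B_R$ such that
$$|f|\le\tfrac12e^{k(U+3s)}\ \text{ on }\overline B_{R-1},\qquad|f-G|\le\tfrac12e^{k(\Phi+3s)}\ \text{ on }\{\eta\ge3s\}\cap\overline B_{R-1}.$$
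\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function of $\eta$ with values in $[0,1]$, equal to $0$ for $\eta\le3s/2$ and to $1$ for $\eta\ge2s$. Then $|G\,\db\chi|\le Ce^{k(\Phi+2s)}$. Since $\Phi$ is psh, H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} gives $v$ on $B_R$ with
$$\db v=G\,\db\chi,\qquad\int_{B_R}|v|^2e^{-2k\Phi}\le Ce^{4ks}.$$
Put $f:=\chi G-v$. As $U\ge\Phi$, we have $\int_{B_R}|f|^2e^{-2kU}\le Ce^{4ks}$. On $\{\eta>2s\}$, the function $v=G-f$ is holomorphic. Both estimates now follow from the mean value inequality on balls of a fixed radius, chosen so that $U$ and $\Phi$ oscillate by less than $s/4$ on them.
\end{proof}

The periods of $k\,d^cU$ need not be integers. We correct them with finitely many fixed divisors, taken with real multiplicities.

\begin{lemma}\label{periods}
There are $\delta>0$ and holomorphic functions $g^0_0,\dots,g^0_b$ on $B_5$ such that, for all constants $c_j$ with $|c_j|\le\delta$, the functions $g_j:=g_j^0+c_j$ have the following properties.
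\begin{itemize}
\item[(a)] $|g_j|\ge\delta$ on $\{\eta\ge\eps\}\cap\overline B_4$.
\item[(b)] At each point of $\overline B_2$, at most $n$ of the numbers $|g_j|$ are less than $\delta$.
\item[(c)] For every $k$, there are $\lambda_j\in[1,2)$ and a holomorphic function $G$ on $\{\eta>\eps\}\cap B_4$ with
$$\log|G|=kU-\sum_j\lambda_j\log|g_j|.$$
\end{itemize}
\end{lemma}

\begin{proof}
Put $O_0:=\{\eta>\eps/10\}\cap B_6$ and $O_1:=\{\eta>\eps/5\}\cap B_5$. Since $O_1\Subset O_0$, the image of $H_1(O_1,\Z)$ in $H_1(O_0,\R)$ is a free abelian group of finite rank $b$. Fix a basis of it. Its elements are linearly independent over $\R$, and we record periods along this basis as vectors in $\R^b$.

As $O_0$ is Stein, every class in $H^1(O_0,\C)$ contains a closed holomorphic $1$-form. The real part of such a form with purely imaginary periods is exact. We thus obtain pluriharmonic functions $h_1,\dots,h_b$ on $O_0$ such that the period vectors of $d^ch_l$ form the standard basis $e_1,\dots,e_b$ of $\R^b$. These functions are bounded on $O_1$.

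Let $p$ be the period vector of $d^cU$ and let $k_0$ be a large integer. Choose $m^0\in\Z^b$ with $|m^0_l-k_0p_l|\le1$ for all $l$, and put $m^j:=m^0+e_j$ for $1\le j\le b$. For $0\le j\le b$, there is a holomorphic function $G_j$ on $O_1$ with
$$\log|G_j|=k_0U+\sum_l(m^j_l-k_0p_l)h_l,$$
because the right-hand side has period vector $m^j$. The sum over $l$ is bounded independently of $k_0$. For $k_0$ large, Lemma \ref{local} with $s=\eps/5$ and $R=5$ gives $g_j^0$ with $|g_j^0/G_j-1|\le1/2$ on $\{\eta\ge\eps\}\cap\overline B_4$.

The image of a holomorphic map $B_5\to\C^{n+1}$ has measure zero. After adding small generic constants, we can therefore assume that no $n+1$ of the $g_j^0$ have a common zero, and that $|g_j^0/G_j-1|\le2/3$ on the same set. By compactness, (a) and (b) hold for $\delta$ small. We can also require $|g_j/G_j-1|<1$ there. Then $d^c\log|g_j|$ and $d^c\log|G_j|$ have the same periods in $\{\eta>\eps\}\cap B_4$.

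Finally, the vectors $m^0,\dots,m^b$ are integral and span $\R^b$. Hence there are $\lambda_j\in[1,2)$ with $kp-\sum_j\lambda_jm^j\in\Z^b$. This proves (c).
\end{proof}

Let $g_j,\lambda_j,G$ be as in Lemma \ref{periods}, with no $g_j$ identically zero. A holomorphic function $f$ on $B_4$ is called \emph{admissible} if
\begin{equation}\label{adm}
|f|\le e^{k(U+3\eps)}\ \text{ on }\overline B_3,\qquad|f-G|\le e^{k(\Phi+3\eps)}\ \text{ on }\{\eta\ge3\eps\}\cap\overline B_3.
\end{equation}
For such an $f$, put
$$w:=\frac1k\Big(\log|f|+\sum_j\lambda_j\log|g_j|\Big).$$
On $\{\eta\ge4\eps\}\cap\overline B_3$, the principal branch $\gamma:=\log(f/G)$ is defined for $k$ large, and
\begin{equation}\label{gamma}
w=U+\tfrac1k\Re\gamma,\qquad|\gamma|\le Ce^{k(3\eps-\eta)}.
\end{equation}
The next lemma glues $w-q$ to $u$. It is the main step of the construction.

\begin{lemma}\label{glue}
Put $A:=n+11$ and $F':=F-\rho+(A+1)\eps$. For $k$ large and for every admissible $f$, there is a function $u'$, $\omega$-flat above $F'$, such that:
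\begin{itemize}
\item[(a)] $u'\le u+(A+1)\eps$ on $X$;
\item[(b)] $u'\ge u-\eps$ at every point where $\rho=0$ or $\eta>(A+1)\eps$;
\item[(c)] $u'\ge w-q-\eps$ on $B_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $\omega+\ddc F'>0$, by (\ref{room}) and convexity.

\medskip\noindent\textbf{Step 1.} We construct a Stein open set. Let $\kappa:X\to[0,1]$ be smooth, equal to $1$ on $B_{3/2}$, with compact support in $B_2$. Put
$$\ell:=\tfrac1k\log|f|-\Phi,\qquad\tau:=(1-\kappa)\eta+\kappa\ell,\qquad\sigma:=\tau+(n+1)\rho,$$
where $\kappa\ell:=0$ on $\{\kappa=0\}$. By (\ref{adm}), we have $\tau\le\eta+3\eps$ on $X$. On $\{\eta>4\eps\}\cap B_3$, the function $k(\ell-\eta)=\Re\gamma-\sum_j\lambda_j\log|g_j|$ is pluriharmonic and uniformly bounded. Therefore
\begin{equation}\label{tau}
\tau=\eta+O(1/k)\quad\text{in the }\mathcal C^2\text{ norm on }\{\eta\ge5\eps\}.
\end{equation}

Let $D:=\{\sigma>9\eps\}$. Outside $B_1$ we have $\sigma\le\eta+3\eps$, so
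$$D\subset B_1\cup\{\eta>6\eps\}.$$
The function $\sigma$ is continuous, with values in $[-\infty,\infty)$, on $B_{3/2}\cup\{\eta>5\eps\}$. Hence $D$ is open and $\{\sigma\ge t\}$ is compact for $t>9\eps$.

On $D\cap B_{3/2}$, the function $f$ has no zero and $-\ddc\sigma=\omega+\ddc(F-(n+1)\rho)$. By (\ref{tau}), the same equality holds on $\{\eta>6\eps\}$ up to $O(1/k)$. So (\ref{room}) gives $-\ddc\sigma\ge C^{-1}\omega$ on $D$ for $k$ large. Thus $-\log(\sigma-9\eps)$ is a strictly psh exhaustion, and $D$ is Stein.

\medskip\noindent\textbf{Step 2.} We solve a Cousin problem on $D$. The form $\gamma\,\db\kappa$ is smooth and $\db$-closed on $D$. On its support, $\eta>6\eps$ and $\rho=0$. By (\ref{gamma}) and (\ref{tau}), its norm is at most $Ce^{k(3\eps-\sigma)}$.

For $k$ large, we have $-2k\,i\partial\db\sigma+\operatorname{Ric}(\omega)\ge\omega$ on $D$. The $L^2$ existence theorem on the Stein K\"ahler manifold $(D,\omega)$, see \cite[Chapter VIII, \S6]{Dem}, gives a smooth function $v$ on $D$ with
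\begin{equation}\label{L2}
\db v=\gamma\,\db\kappa,\qquad\int_D|v|^2e^{2k\sigma}\,\omega^n\le Ce^{6k\eps}.
\end{equation}
So $v$ is holomorphic on $D\cap B_{3/2}$, and $\kappa\gamma-v$ is holomorphic on $D\cap\{\eta>6\eps\}$. Define
$$u^\sharp:=\begin{cases}w-q-\frac1k\Re v&\text{on }D\cap B_{3/2},\\[2pt]u+\frac1k\Re(\kappa\gamma-v)&\text{on }D\cap\{\eta>6\eps\}.\end{cases}$$
The two formulas agree on the overlap by (\ref{gamma}). The function $u^\sharp$ is $\omega$-psh on $D$ and continuous with values in $[-\infty,\infty)$. Moreover, $\omega+\ddc u^\sharp=0$ wherever $u^\sharp$ is finite.

\medskip\noindent\textbf{Step 3.} Put
$$D':=\{\tau>-\rho+A\eps\}=\{\sigma>n\rho+A\eps\}\Subset D.$$
We claim that $|v|\le1$ on $\overline{D'}$ for $k$ large. Let $x\in\overline{D'}$.

Suppose first that $\eta(x)\ge7\eps$. On the ball of radius $1/k$ about $x$, we have $\eta>6\eps$ and $\sigma=\sigma(x)+O(1/k)$. In particular, this ball lies in $D$. There $|\kappa\gamma|\le Ce^{-3k\eps}$. The mean value inequality for $\kappa\gamma-v$, together with (\ref{L2}), gives
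$$|v(x)|\le Ck^ne^{k(3-A)\eps}+Ce^{-3k\eps}\le1.$$

Suppose now that $\eta(x)<7\eps$. Then $\tau(x)<10\eps<A\eps$, so $\rho(x)>0$ and $x\in B_1$. Hence
$$|f(x)|\ge e^{k(\Phi(x)-\rho(x)+A\eps)}.$$
By (\ref{adm}) and Cauchy's inequality, $|\nabla f|\le e^{k(\Phi(x)+11\eps)}$ on a ball of fixed radius about $x$. Put $r:=e^{-k(\rho(x)+\eps)}$. On the ball of radius $r$ about $x$, we get $|f-f(x)|\le|f(x)|/2$, and so $\sigma=\sigma(x)+O(1/k)$. This ball lies in $D\cap B_{3/2}$, where $v$ is holomorphic. Since $\sigma(x)\ge n\rho(x)+A\eps$, we obtain
$$|v(x)|\le Cr^{-n}e^{k(3\eps-\sigma(x))}\le Ce^{k(n+3-A)\eps}\le1.$$
The claim is proved. This estimate is the reason for the factor $n+1$ in (\ref{room}).

\medskip\noindent\textbf{Step 4.} The $g_j$ are bounded from above on $B_2$. By Step 3 and (\ref{tau}), it follows that $u^\sharp\le F+\tau+C/k$ on $\overline{D'}$. Hence $u^\sharp<F'$ on $\partial D'$ for $k$ large. Put
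$$u':=\max\{u^\sharp,F'\}\ \text{ on }D',\qquad u':=F'\ \text{ on }X\setminus D'.$$
This function is continuous and $\omega$-psh, and by Step 2 it is $\omega$-flat above $F'$.

Property (a) follows from $F\le u$ and $F+\tau\le u+3\eps$. If $\eta(x)>(A+1)\eps$, then $x\in D'$ by (\ref{tau}), and $u^\sharp(x)=u(x)+O(1/k)$. If $\eta(x)\le(A+1)\eps$ and $\rho(x)=0$, then $F'(x)\ge u(x)$. This proves (b).

Finally, on $B_1\cap D'$ we have $u^\sharp\ge w-q-1/k$. On $B_1\setminus D'$ we have $w-q\le F+\ell+C/k\le F'$. This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
We restore the index $i$. It suffices to prove the statement with $\eps$ multiplied by a constant depending only on $n$.

By the Ohsawa-Takegoshi theorem and compactness, there are an integer $k_1$ and finitely many holomorphic functions $a_{i,l}$ on $B_4$ such that
$$e^{k_1(\Phi_i-\eps)}\le\max_l|a_{i,l}|\le e^{k_1(\Phi_i+\eps)}\quad\text{on }\overline B_3.$$
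Let $k$ be a large multiple of $k_1$. Let $c=(c_{i,j})$ be constants as in Lemma \ref{periods}, and let $G_i$ be the corresponding functions. Let $f_i^0$ be obtained from $G_i$ by Lemma \ref{local}, with $s=\eps$ and $R=4$. For any $\xi=(\xi_{i,l})$ with $|\xi_{i,l}|\le1$, the function
$$f_i:=f_i^0+\sum_l\xi_{i,l}\,a_{i,l}^{k/k_1}$$
satisfies (\ref{adm}). Put $t:=e^{-10(n+1)k\eps}$ and $r:=te^{-8k\eps}$, and define
$$Z_i(t):=\big\{x\in\overline B_2:\ |f_i(x)|\le te^{k\Phi_i(x)}\ \text{ or }\ \min_j|g_{i,j}(x)|\le t\big\}.$$

We first check that
\begin{equation}\label{ball}
x\in Z_i(t)\cap\overline B_1\quad\Longrightarrow\quad B(x,r)\subset Z_i(3t).
\end{equation}
This is clear if some $|g_{i,j}(x)|\le t$. Otherwise $|f_i(x)|\le te^{k\Phi_i(x)}$, which forces $\eta_i(x)<4\eps$ by (\ref{adm}). Then $|\nabla f_i|\le e^{k(\Phi_i(x)+8\eps)}$ on a ball of fixed radius about $x$, and (\ref{ball}) follows.

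Now choose all the $c_{i,j}$ and $\xi_{i,l}$ independently and uniformly in their discs. Let $Y_i:=\{\min_j|g_{i,j}|\le3t\}$, and let $y\in\overline B_2$. For fixed $c$, the events $y\in Z_i(3t)$ are independent. The $i$-th one has probability at most
$$\mathbf 1_{Y_i}(y)+9t^2e^{2k\eps},$$
because $|a_{i,l}(y)|^{k/k_1}\ge e^{k(\Phi_i(y)-\eps)}$ for some $l$. As $c$ varies, the events $y\in Y_i$ are independent and have probability $O(t^2)$. Consider
$$Q:=\sum_i\vol Z_i(3t)+r^{-2n}\sum_{|I|=n+1}\vol\Big(\bigcap_{i\in I}Z_i(3t)\Big).$$
The average of $Q$ in $\xi$ is thus bounded by a function of $c$ whose own average is at most
$$Ct^2e^{2k\eps}+Cr^{-2n}\big(t^2e^{2k\eps}\big)^{n+1}\le Ce^{-18k\eps}.$$
We can therefore choose first $c$, and then $\xi$, so that $Q\le Ce^{-18k\eps}$. For $k$ large, no $g_{i,j}$ is then identically zero, and the sets
$$E_i:=Z_i(t)\cap\overline B_1\cap\{\eta_i\le(A+1)\eps\}$$
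have volume at most $\eps$. By (\ref{ball}), a common point of $n+1$ of them would give $Q\ge C^{-1}$. So there is no such point.

Let $u_i'$ be given by Lemma \ref{glue}. On $B_1\setminus Z_i(t)$, Lemma \ref{periods} (b) gives
$$w_i\ge\Phi_i+(2n+1)\frac{\log t}k-\frac Ck\ge\Phi_i-A'\eps,\qquad A':=10(n+1)(2n+1)+1.$$
Together with Lemma \ref{glue} (b) and (c), this shows that $u_i'\ge u_i-(A+A'+2)\eps$ outside $E_i$. The upper bound is Lemma \ref{glue} (a). Subtracting the constant $(A+1)\eps$ from $u_i'$ and from $F'$ completes the proof.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec3}

\begin{proof}[Proof of Theorem \ref{th1}]
Take finitely many charts whose balls $B_1$ cover $X$, and a subordinate partition of unity $\chi_1,\dots,\chi_p$. Fix an integer $m$ so large that
\begin{equation}\label{small}
\omega_i-\frac1m\sum_lt_l\,\ddc\chi_l>0\quad\text{for all $i$ and all }t_l\in[0,n+1].
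\end{equation}
Let $\rho_0,\rho_1,\dots$ be the sequence $\chi_1/m,\dots,\chi_p/m$ repeated periodically. Put $F_0:=0$ and $F_{j+1}:=F_j-\rho_j$. Then $F_j\ge-j$, and $F_j$ decreases uniformly to $-\infty$. Since $\sum_l\chi_l=1$, condition (\ref{small}) shows that $F_j$ and $F_j-(n+1)\rho_j$ are strictly $\omega_i$-psh for all $i$ and $j$.

Put $\eps_j:=\eps'2^{-j^2}$, where $\eps'>0$ is so small that $\sum_j\eps_j<\min\{\eps/2,\,1/4,\,\vol(X)\}$. Start from $u_{i,0}:=0$ and apply Proposition \ref{step} repeatedly, with $F_j,\rho_j,\eps_j$ at the $j$-th step. We obtain functions $u_{i,j}$, $\omega_i$-flat above $F_j$, and sets $E_{i,j}\subset\{u_{i,j}\le F_j+\eps_j\}$. The sequence $u_{i,j}+\sum_{l\ge j}\eps_l$ is decreasing in $j$. Let $\psi_i$ be its limit.

Outside $\bigcup_{l\ge j}E_{i,l}$, we have $\psi_i\ge u_{i,j}-1\ge-j-1$. Taking $j=0$, we see that $\psi_i\not\equiv-\infty$, so $\psi_i$ is $\omega_i$-psh. Moreover,
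$$\vol\{\psi_i<-j-1\}\le\sum_{l\ge j}\eps_l=O(2^{-j^2}).$$
This proves (ii).

Suppose that $\psi_i(x)>-\infty$. Since $u_{i,j}\ge\psi_i-1$ and $F_j\to-\infty$, there are $j$ and a neighborhood $W$ of $x$ on which $u_{i,j}>F_j+1$. By induction on $l\ge j$, we have $u_{i,l}>F_l+3/4$ on $W$, and $W$ does not meet $E_{i,l}$. So $u_{i,l}$ converges uniformly on $W$, and $\omega_i+\ddc u_{i,l}=0$ there. This proves (i).

Let $|I|=n+1$ and put $M_j:=\max_{i\in I}u_{i,j}$. Clearly $M_{j+1}\le M_j+\eps_j$. Given $x\in X$, choose $i\in I$ with $u_{i,j}(x)=M_j(x)$. If $x\notin E_{i,j}$, then $M_{j+1}(x)\ge M_j(x)-\eps_j$. Otherwise $M_j(x)\le F_j(x)+\eps_j$, and there is $i'\in I$ with $x\notin E_{i',j}$. In that case
$$M_{j+1}(x)\ge u_{i',j}(x)-\eps_j\ge F_j(x)-\eps_j\ge M_j(x)-2\eps_j.$$
Hence $M_j$ converges uniformly to $\max_{i\in I}\psi_i$. As $M_0=0$, we get (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
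By Theorem \ref{th1} (i), the components $L_j$ of $L$ are pluriharmonic and the functions $e^{\psi_i}$ are continuous on $X$. If $|L_j(x)|\le R$ for all $j$, then (iii) gives $\min_i\psi_i(x)\ge-\eps-2R$. The set where this last inequality holds is a compact subset of $X^\circ$. So $L$ is proper.

Let $f\le h_\Sigma+O(1)$ be convex. On $X^\circ$, we have
$$\omega+\ddc u_f=\ddc(f\circ L)\ge0,\qquad u_f\le\max_i\psi_i+O(1).$$
Hence $u_f$ extends to an $\omega$-psh function across the closed pluripolar set $X\setminus X^\circ$. A subgradient of $f$ belongs to $\Sigma$. Therefore $u_f$ is bounded from below, up to a constant, by a convex combination of the $\psi_i$. So its Lelong numbers vanish.

Consider the smooth positive measure $\nu:=n!\,\wedge_{j=1}^ndL_j\wedge d^cL_j$ on $X^\circ$. For smooth functions $f_1,\dots,f_n$ on $\R^n$, the pluriharmonicity of $L$ gives
\begin{equation}\label{disc}
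\wedge_{j=1}^n\ddc(f_j\circ L)=\big(\mathcal D(f_1'',\dots,f_n'')\circ L\big)\,\nu.
\end{equation}
Here $\mathcal D$ is the mixed discriminant, with $\mathcal D(H,\dots,H)=\det H$. Since $L$ is proper, $\mu:=L_*\nu$ is a Radon measure on $\R^n$. We claim that
\begin{equation}\label{leb}
\mu=n!\Big(\int_X\alpha^n\Big)\,dx.
\end{equation}

Let $\chi$ be a test function on $\R^n$, and let $f$ be a quadratic form with positive definite Hessian $H$. The function $\chi\circ L$ has compact support in $X^\circ$. By Stokes' theorem and (\ref{disc}),
$$0=\int_{X^\circ}\ddc(\chi\circ L)\wedge\big(\ddc(f\circ L)\big)^{n-1}=\frac{\det H}n\int_{\R^n}\operatorname{tr}(H^{-1}\chi'')\,d\mu.$$
As $H$ is arbitrary, all second derivatives of $\mu$ vanish. So $\mu$ has an affine density. This density is nonnegative on $\R^n$, hence equal to a constant $c$.

To find $c$, take $f(x)=\log(1+\sum_je^{x_j})$. Then $u_f=\log\sum_ie^{\psi_i}$ is bounded, by Theorem \ref{th1} (iii). Its Monge-Amp\`ere measure has mass $\int_X\alpha^n$ and does not charge $X\setminus X^\circ$. Thus
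$$\int_X\alpha^n=c\int_{\R^n}\det(f'')\,dx=c\vol(\Sigma)=\frac c{n!}.$$
This proves (\ref{leb}).

The functions $u_{f_j}$ are continuous on $X^\circ$, whose complement is pluripolar. So the non-pluripolar product in (\ref{push}) is the trivial extension of the Bedford-Taylor product $\wedge_j\ddc(f_j\circ L)$ on $X^\circ$. For smooth $f_j$, formula (\ref{push}) follows from (\ref{disc}) and (\ref{leb}). The general case follows by mollifying the $f_j$. Indeed, the real and complex Monge-Amp\`ere operators are continuous under locally uniform convergence, and $L$ is proper. Finally, $\MA(h_{P_1},\dots,h_{P_n})$ has total mass $\MV(P_1,\dots,P_n)$, which gives (\ref{BK}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Put $a_k:=v_k/v_{k-1}$, with $a_k:=0$ if $v_{k-1}=0$. Then $1\ge a_1\ge\dots\ge a_n\ge0$ and $v_k=a_1\cdots a_k$. Let
$$P:=\operatorname{conv}(0,a_1e_1,\dots,a_ne_n)\subset\Sigma,\qquad T:=T_P.$$
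The current $T_\Sigma$ has the bounded potential $\max_i\psi_i$. By (\ref{mono}), we can replace $\omega$ by $T_\Sigma$ when computing masses. So (\ref{BK}) gives
\begin{equation}\label{mixed}
\int_X\langle T_{P_1}\wedge\dots\wedge T_{P_k}\rangle\wedge\omega^{n-k}=n!\,\MV(P_1,\dots,P_k,\Sigma,\dots,\Sigma)\int_X\alpha^n.
\end{equation}
For $P_1=\dots=P_k=P$, the coefficient $n!\,\MV(\cdots)$ equals $a_1\cdots a_k=v_k$, by Shephard's formula for these simplices \cite{She}. For the segments $P_j=[0,e_j]$, it equals $1$.

Recall that two $(k,k)$-classes $\gamma\le\gamma'$ with $\int_X(\gamma'-\gamma)\wedge\alpha^{n-k}=0$ are equal. Hence (\ref{mono}) and (\ref{mixed}) give
$$\{\langle T_{[0,e_1]}\wedge\dots\wedge T_{[0,e_k]}\rangle\}=\alpha^k.$$
Since $[0,a_je_j]\subset P$, the current $T_{[0,a_je_j]}$ is more singular than $T$. On $X^\circ$, it equals $a_jT_{[0,e_j]}$. Using (\ref{mono}) again, we get
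$$\{\langle T^k\rangle\}\ge\{\langle T_{[0,a_1e_1]}\wedge\dots\wedge T_{[0,a_ke_k]}\rangle\}=v_k\,\alpha^k.$$
By (\ref{mixed}), both sides have the same product with $\alpha^{n-k}$. So they are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Put $g_3:=\max\{g_1,g_2\}$, $f_j:=g_j^*$ and $u_j:=u_{f_j}$. The functions $f_j-h_\Sigma$ are bounded, hence so are the $u_j$. Let $E$ be the Monge-Amp\`ere energy:
$$E(u)-E(u')=\frac1{n+1}\sum_{l=0}^n\int_X(u-u')\,(\omega+\ddc u)^l\wedge(\omega+\ddc u')^{n-l}.$$
By \cite{Dar}, we have $d_1(u_1,u_2)=E(u_1)+E(u_2)-2E(u_*)$, where $u_*$ is the largest $\omega$-psh function below $\min\{u_1,u_2\}$.

The function $f_3$ is the convex envelope of $\min\{f_1,f_2\}$, and its real Monge-Amp\`ere measure is carried by the contact set. Hence $u_3\le u_*$ on $X$. By (\ref{push}), we also have $u_*\le\min\{u_1,u_2\}=u_3$ almost everywhere for $(\omega+\ddc u_3)^n$. The domination principle \cite{BEGZ} gives $u_*=u_3$.

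Since $u_j-u_3=(f_j-f_3)\circ L$, formula (\ref{push}) shows that $E(u_j)-E(u_3)$ is $n!\int_X\alpha^n$ times the corresponding difference of real Monge-Amp\`ere energies. That difference equals $\int_\Sigma(g_3-g_j)\,dx$, see \cite[\S2]{BB}. Adding the cases $j=1,2$ gives the result.
\end{proof}

We conclude with an example in which analytic singularities give nothing.

\begin{example}
Let $X$ be a very general complex torus of dimension $n\ge2$, so that its proper analytic subsets are finite. For a current with analytic singularities in a K\"ahler class $\alpha$, only the top power can lose mass. Now fix $0\le p<n$ and let
$$T:=\omega+\ddc\max\{\psi_0,\dots,\psi_p\}.$$
This is $T_P$ for $P=\operatorname{conv}(0,e_1,\dots,e_p)$. Its potential is continuous outside $K_0\cap\dots\cap K_p$ and has zero Lelong numbers. By the proof of Corollary \ref{cor1},
$$\{\langle T^k\rangle\}=\alpha^k\ \text{ for }k\le p,\qquad\langle T^{p+1}\rangle=0.$$
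These are the products given by $p+1$ general sections of a very ample line bundle, although $X$ carries no nonconstant meromorphic function.
\end{example}

\end{document}
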